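\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\par\medskip\noindent{\it Proof}.}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}

\title{Stochastic areas, Symmetrization and Magnetic ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Steiner symmetrization in the planes of a constant magnetic field lowers the bottom of the spectrum of a magnetic Schr\"odinger operator. It follows that, in dimensions two and three and for every field strength, each ground state of the focusing nonlinear Schr\"odinger equation is positive and rotationally symmetric, up to a phase and a magnetic translation. The same holds for rotating attractive condensates and for the magnetic polaron. We also obtain the magnetic Faber--Krahn inequality in $\C^n$, with the optimal stability exponent. A central role is played by the change of measure that computes the law of the stochastic area.
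\end{abstract}

\tableofcontents

\section{Introduction}

The Fourier transform of the stochastic area is the heat semigroup of a charged particle in a constant magnetic field. When the data are invariant by rotations, a change of measure removes the oscillations from this transform and leaves a positive semigroup. In this paper we show that the same change of measure gives a sharp bound when the data have no symmetry, and we use this bound to determine the shape of magnetic ground states.

\bigskip
\noindent\textbf{Stochastic area and Yor's change of measure}
\medskip

We write the points of $\R^d=\C^n\times\R^k$, $n\ge1$, $k\ge0$, as $x=(z,y)$, and set $r=|z|$ and $\alpha=\mathrm{Im}\sum_j\bar z_jdz_j$. Throughout, $\lambda>0$ is fixed and
\[
\nabla^\lambda=\nabla+i\lambda\alpha,\qquad Q(\psi)=\int|\nabla^\lambda\psi|^2 .
\]
Up to an isometry and a change of gauge, every nonzero constant magnetic field in dimension two or three has this form. For an open set $\Omega$ and a Borel function $V$ on $\Omega$, locally bounded and bounded above, let
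\[
E(\Omega,V)=\inf\Big\{Q(\psi)-\int V|\psi|^2:\ \psi\in C_c^\infty(\Omega),\ \|\psi\|_2=1\Big\}.
\]
Let $X=(Z,Y)$ be a Brownian motion in $\R^d$, with stochastic area $S_t=\int_{X[0,t]}\alpha$ and exit time $T_\Omega$. Then $e^{-tE(\Omega,V)/2}$ is the norm on $L^2(\Omega)$ of
\[
f\longmapsto\E_x\Big(e^{i\lambda S_t+\frac12\int_0^tV(X_s)ds}f(X_t)\,;\ t<T_\Omega\Big).
\]

If $\Omega$, $V$ and $f$ are invariant by the rotations of $\C^n$, one may replace $e^{i\lambda S_t}$ by $\exp(-\frac{\lambda^2}2\int_0^t|Z_s|^2ds)$. Yor \cite{Yor} absorbed this weight into a Girsanov density, under which $Z$ is an Ornstein--Uhlenbeck process, and so recovered L\'evy's area formula. Baudoin and Wang \cite{BW} extended the method to $\mathbb{CP}^n$ and $\mathbb{CH}^n$, where Jacobi diffusions take the place of the Ornstein--Uhlenbeck process; see also \cite{BDW}. This idea is our starting point.

\bigskip
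\noindent\textbf{Symmetrization in a magnetic field}
\medskip

Let $\sharp$ denote Steiner symmetrization in the variable $z$ (see the Appendix). In the first part of the paper we prove (see Theorem \ref{comparison}) that
\begin{equation}\label{main}
E(\Omega,V)\ \ge\ E(\Omega^\sharp,V^\sharp),
\end{equation}
and we analyse the case of equality on the whole space (see Theorem \ref{equality}).

The classical proof is not available, because $Q(|\psi|^\sharp)\le Q(\psi)$ is false. For instance, when $d=2$ the function $\bar ze^{-\lambda r^2/2}$ lies in the lowest Landau level, and the rearrangement of its modulus does not. We show instead that $Q(\psi)$ dominates a one-sided version of the energy of $v=|\psi|^\sharp$, which only counts the places where $e^{\lambda r^2/2}v$ decreases with $r$. The change of measure, followed by a monotone coupling, then shows that for the symmetrized problem this product decreases everywhere. Thus nothing is lost by using the one-sided energy.

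The closest earlier result is that of Erd\H{o}s \cite{Er}, who proved \eqref{main} for $d=2$ and $V=0$. The idea of computing the magnetic flux through the level sets of $|\psi|$ is his, and a related integration by parts appears in Loss and Thaller \cite{LT}. Avron, Herbst and Simon \cite{AHS} showed that for potentials which are already symmetric the ground state has no angular momentum. The inequality of Nicola and Tilli \cite{NT} is the counterpart of \eqref{main} inside the lowest Landau level.

\bigskip
\noindent\textbf{Ground states of nonlinear equations}
\medskip

In the second part we study the ground states of
\begin{equation}\label{NLS}
-(\nabla^\lambda)^2\psi+m\psi=|\psi|^{p-2}\psi ,
\end{equation}
that is, up to a constant factor, the minimizers of $(Q(\psi)+m\|\psi\|_2^2)/\|\psi\|_p^2$. Esteban and Lions \cite{EL} constructed ground states in 1989, as well as cylindrically symmetric solutions. The question whether ground states must be symmetric goes back to their work. Bonheure, Nys and Van Schaftingen \cite{BNV} answered it for weak fields by a perturbation argument. Dolbeault, Esteban, Laptev and Loss \cite{DELL} gave bounds on the minimal value and numerical evidence for symmetry in the plane. To our knowledge, the question has remained open for fields of arbitrary strength.

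We prove (see Theorem \ref{ground}) that for every $\lambda>0$ and every subcritical $p$, all ground states are positive functions of $(r,y)$, up to a phase and a magnetic translation. When $k=0$ this implies their uniqueness. The method also applies under a mass constraint (see Theorem \ref{mass}). In particular, the ground states of an attractive condensate in a rotating harmonic trap never have vortices. Guo, Luo and Yang \cite{GLY} had proved this in the plane for couplings close to collapse.

This settles the symmetry question for all constant fields in dimensions two and three. In dimension $d\ge4$ we only treat the fields $\lambda\,d\alpha$, which have the same strength in all their planes. We do not settle the case of two different nonzero strengths.

\bigskip
\noindent\textbf{Faber--Krahn inequalities}
\medskip

For $k=0$ and $V=0$, inequality \eqref{main} says that the ball minimizes the first magnetic Dirichlet eigenvalue in $\C^n$, for every $n$. We prove (see Theorem \ref{stability}) that the deficit controls the square of the Fraenkel asymmetry, and this exponent is optimal. Ghanta, Junge and Morin \cite{GJM} had obtained a planar estimate with a larger exponent. Finally, the densities of \cite{BW} give \eqref{main} on $\mathbb{CH}^1$ and $\mathbb{CP}^1$, and reduce it on $\mathbb{CH}^n$ to the isoperimetric inequality (see Theorem \ref{curved}).

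\section{Stochastic areas and symmetrization in $\C^n\times\R^k$}

Let $J$ be the multiplication by $i$ in $\C^n$, so that $\alpha$ is identified with the vector field $Jz$. The space $\cH=\{\psi\in L^2:\nabla^\lambda\psi\in L^2\}$ contains $C_c^\infty$ as a dense subspace, and $|\psi|\in H^1$ for every $\psi\in\cH$ (see \cite[Chapter 7]{LL}). The form $Q$ is invariant under the magnetic translations
\[
(\tau_\zeta\psi)(z,y)=e^{-i\lambda\langle J\zeta,z\rangle}\psi(z-\zeta,y),\qquad\zeta\in\C^n .
\]

We call a real function \emph{symmetric} if it depends only on $(r,y)$ and is nonincreasing in $r$. On real functions of $(r,y)$ the form $Q$ coincides with
\[
Q_0(v)=\int|\nabla v|^2+\lambda^2r^2v^2 ,
\]
which is the form of $H_0=-\Delta+\lambda^2r^2$. We define $E_0(\Omega,V)$ as $E(\Omega,V)$, with $Q_0$ in place of $Q$ and real test functions. The function $G=e^{-\lambda r^2/2}$ satisfies $H_0G=2n\lambda G$. For a nonnegative symmetric $v\in H^1$ we set
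\begin{equation}\label{defR}
\ell=v_r+\lambda rv=G\,\partial_r(v/G),\qquad
\cR(v)=\int2n\lambda v^2+(\ell_-)^2+|\nabla_yv|^2 ,
\end{equation}
where $\ell_\pm=\max(\pm\ell,0)$. Since $\ell_-\le|v_r|$, the one-sided energy $\cR(v)$ is finite.

\subsection{Magnetic flux through the level sets}

The first step is a family of lower bounds for $Q(\psi)$ which involve only $|\psi|$.

\begin{lemma}\label{flux}
Assume $k=0$. Let $\psi\in\cH$ and $u=|\psi|$. Let $c:[0,\infty)\to[0,1]$ be a Borel function and $K(t)=\int_0^tc(s)s\,ds$. Then
\[
Q(\psi)\ \ge\ \int(1-c(u)^2)|\nabla u|^2+4n\lambda\int K(u).
\]
\end{lemma}

\begin{proof}
On $\{u>0\}$ we define a real vector field $\beta$ by $\bar\psi\,\nabla^\lambda\psi=u\nabla u+iu^2\beta$, and we put $\xi=-J\beta$. On $\{u=0\}$ we put $\xi=0$. Then $|\nabla^\lambda\psi|^2=|\nabla u|^2+u^2|\xi|^2$ almost everywhere. We claim that
\begin{equation}\label{stokes}
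-\int c(u)\,u\,\xi\cdot\nabla u=2n\lambda\int K(u).
\end{equation}

Suppose first that $\psi\in C_c^\infty$ and $c\in C_c^\infty(0,\infty)$. Near a point where $u>0$ we can write $\psi=ue^{i\theta}$. Then $\xi=\lambda z-J\nabla\theta$, and therefore
\begin{equation}\label{div}
\mathrm{div}\,\xi=2n\lambda\quad\text{on }\{u>0\}.
\end{equation}
The function $K(u)$ is smooth, with compact support in $\{u>0\}$, so \eqref{stokes} follows by integration by parts.

For such a $c$, the integrand on the left of \eqref{stokes} is a real quadratic form in $\nabla^\lambda\psi$, whose coefficients are bounded continuous functions of $\psi$. Hence both sides are continuous on $\cH$, and \eqref{stokes} holds for all $\psi\in\cH$. A general $c$ is an almost everywhere limit of functions in $C_c^\infty(0,\infty)$ with values in $[0,1]$. Since $\nabla u=0$ almost everywhere on the preimage by $u$ of a null set, dominated convergence proves the claim.

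It remains to integrate $u^2|\xi|^2\ge-2c(u)u\,\xi\cdot\nabla u-c(u)^2|\nabla u|^2$.
\end{proof}

We now symmetrize and then choose $c$. Still for $k=0$, let $v=u^\sharp$. For a bounded Borel function $q\ge0$, set
\[
\cD_q(u)=\int q(u)|\nabla u|^2-\int q(v)|\nabla v|^2 .
\]
This quantity is linear in $q$. It is nonnegative, by the P\'olya--Szeg\H{o} inequality applied to the function $\int_0^u\sqrt{q(s)}\,ds$. For a number $c\in[0,1]$ we also set, at each point,
\[
I(c)=(1-c^2)v_r^2+2c\lambda rv|v_r|\ \ge0 .
\]

\begin{proposition}\label{slice}
Assume $k=0$. For every Borel function $c:[0,\infty)\to[0,1]$,
\begin{equation}\label{withc}
Q(\psi)\ \ge\ \cD_{1-c^2}(u)+\int I(c(v)).
\end{equation}
Moreover, there is such a function $c_v$ with $c_v(v)=\min(1,\lambda rv/|v_r|)$ wherever $v_r\neq0$, and $\int I(c_v(v))=\cR(v)$.
\end{proposition}

\begin{proof}
The function $K(v)$ is locally absolutely continuous in $r>0$ and decreases to zero. Since $|B_r|=r|\partial B_r|/2n$, Tonelli's theorem gives
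\begin{equation}\label{tonelli}
2n\int K(u)=2n\int K(v)=\int r\,c(v)\,v|v_r| .
\end{equation}
Thus \eqref{withc} is a restatement of Lemma \ref{flux}.

Let $r(t)$ be the radius of the ball $\{v>t\}$. At a radius $r$ where $v_r$ exists and is not zero, we have $r=r(v(r))$. We therefore define $c_v(t)=\min\big(1,\lambda r(t)t/|v_r(r(t))|\big)$ when this derivative exists and is not zero, and $c_v(t)=1$ otherwise. By separating the cases $|v_r|\le\lambda rv$ and $|v_r|>\lambda rv$, we find
\[
I(c_v(v))=2\lambda rv|v_r|+(\ell_-)^2 .
\]
By \eqref{tonelli} with $c=1$, the first term has integral $2n\lambda\int v^2$.
\end{proof}

\begin{theorem}\label{PS}
For every $k\ge0$ and $\psi\in\cH$ we have $Q(\psi)\ge\cR(v)$, where $u=|\psi|$ and $v=u^\sharp$. If equality holds, then $\|\nabla_yu\|_2=\|\nabla_yv\|_2$, and for almost every $y$ the slices $u(\cdot,y)$ and $v(\cdot,y)$ satisfy $\cD_{1-c_v^2}(u)=0$.
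\end{theorem}

\begin{proof}
We apply Proposition \ref{slice} to almost every slice $\psi(\cdot,y)$ and integrate in $y$. We then add the inequality $\|\nabla_y\psi\|_2^2\ge\|\nabla_yu\|_2^2\ge\|\nabla_yv\|_2^2$.
\end{proof}

\subsection{Change of measure and monotonicity}

The second step concerns the symmetrized problem.

\begin{lemma}\label{yor}
Let $\Omega=\Omega^\sharp$ be a bounded connected open set, and let $W$ be a bounded symmetric function on $\Omega$. Let $\varphi>0$ be the Dirichlet ground state of $H_0-W$ in $\Omega$. Then $\varphi$ is of class $C^1$ in $\Omega$, and $\varphi/G$ is symmetric.
\end{lemma}

\begin{proof}
By It\^o's formula,
\begin{align*}
M_t&=\exp\Big(-\lambda\int_0^t\langle Z_s,dZ_s\rangle-\frac{\lambda^2}2\int_0^t|Z_s|^2ds\Big)\\
&=e^{n\lambda t}\,\frac{G(Z_t)}{G(Z_0)}\exp\Big(-\frac{\lambda^2}2\int_0^t|Z_s|^2ds\Big).
\end{align*}
This local martingale is bounded on bounded time intervals, so it is the density process of a probability $\mathbb P^\lambda_x$. By Girsanov's theorem, under $\mathbb P^\lambda_x$ the process $Y$ is still a Brownian motion, and $|Z|$ is an independent diffusion with generator
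\[
\frac12\frac{\partial^2}{\partial r^2}+\Big(\frac{2n-1}{2r}-\lambda r\Big)\frac{\partial}{\partial r}.
\]
The Feynman--Kac formula for the Dirichlet semigroup in $\Omega$ becomes
\begin{equation}\label{FK}
\frac{e^{-t(H_0-W)/2}G\,(x)}{G(x)}=e^{-n\lambda t}\,\E_x^\lambda\Big(e^{\frac12\int_0^tW(|Z_s|,Y_s)ds}\,;\ t<T_\Omega\Big).
\end{equation}

Consider two copies of $(|Z|,Y)$ started at $(r_1,y)$ and $(r_2,y)$, with $r_1<r_2$. We use the same $Y$ for both, and we let the radial parts move together once they have met. The first radial part then never exceeds the second. The slices of $\Omega$ are centered balls, so the first copy leaves $\Omega$ no earlier than the second. Up to the exit time of the second, it also sees a larger value of $W$. Hence \eqref{FK} is a symmetric function of $x$.

We multiply \eqref{FK} by $e^{tE_0(\Omega,W)/2}$ and let $t\to\infty$. The left side converges in $L^2(\Omega)$ to a positive multiple of $\varphi/G$, which is therefore symmetric. The regularity follows from the interior $W^{2,s}$ estimates, $s<\infty$.
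\end{proof}

This monotonicity is exactly what is needed to bound the one-sided energy from below.

\begin{lemma}\label{picone}
Let $W$ be locally bounded on an open set $\Omega=\Omega^\sharp$. Let $\varphi>0$ be a $C^1$ weak solution of $H_0\varphi=(W+E)\varphi$ in $\Omega$ such that $\varphi/G$ is symmetric, and put $\sigma=-\partial_r\log(\varphi/G)\ge0$. For every nonnegative symmetric $v\in H^1$ with compact support in $\Omega$,
\[
\cR(v)-\int(W+E)v^2=\int\Pi(v),
\]
where
\[
\Pi(v)=(\ell+\sigma v)^2-(\ell_+)^2+|\nabla_yv-v\nabla_y\log\varphi|^2\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
Testing the equation against $v^2/\varphi$ gives the ground state representation
\begin{equation}\label{GSR}
Q_0(v)-\int(W+E)v^2=\int|\nabla v-v\nabla\log\varphi|^2 .
\end{equation}
The radial component of $\nabla v-v\nabla\log\varphi$ is $\ell+\sigma v$. On the other hand, $\int rvv_r=-n\int v^2$, so that
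\begin{equation}\label{Q0R}
Q_0(v)=\cR(v)+\int(\ell_+)^2 .
\end{equation}
This proves the identity. Finally $|\ell+\sigma v|\ge\ell_+$, because $\sigma v\ge0$.
\end{proof}

\subsection{Comparison theorem and cases of equality}

The two steps now combine to give \eqref{main}.

\begin{theorem}\label{comparison}
Let $\Omega\subset\C^n\times\R^k$ be a nonempty open set, and let $V$ be a Borel function on $\Omega$, locally bounded and bounded above. Then
\[
E(\Omega,V)\ \ge\ E(\Omega^\sharp,V^\sharp)=E_0(\Omega^\sharp,V^\sharp).
\]
\end{theorem}

\begin{proof}
Let $\psi\in C_c^\infty(\Omega)$ and $v=|\psi|^\sharp$. Choose an open set $\Omega_1\Subset\Omega$ containing the support of $\psi$, and let $W$ be the symmetrization of $V|_{\Omega_1}$. Then $W$ is bounded, $W\le V^\sharp$ on $\Omega_1^\sharp\subset\Omega^\sharp$, and $v$ has compact support in $\Omega_1^\sharp$. By Theorem \ref{PS} and the Hardy--Littlewood inequality,
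\[
Q(\psi)-\int V|\psi|^2\ \ge\ \cR(v)-\int Wv^2 .
\]
Each connected component $O$ of $\Omega_1^\sharp$ satisfies $O=O^\sharp$ and $E_0(O,W)\ge E_0(\Omega^\sharp,V^\sharp)$. By Lemmas \ref{yor} and \ref{picone}, applied in each component, the right side is at least $E_0(\Omega^\sharp,V^\sharp)\int v^2$. Therefore $E(\Omega,V)\ge E_0(\Omega^\sharp,V^\sharp)$.

Conversely, let $\chi\in C_c^\infty(\Omega^\sharp)$ be real and let $w=|\chi|^\sharp$. By the P\'olya--Szeg\H{o} and Hardy--Littlewood inequalities, $Q(w)=Q_0(w)\le Q_0(\chi)$ and $\int V^\sharp w^2\ge\int V^\sharp\chi^2$. Hence $E(\Omega^\sharp,V^\sharp)\le E_0(\Omega^\sharp,V^\sharp)$. The first part, applied to $(\Omega^\sharp,V^\sharp)$, gives the reverse inequality.
\end{proof}

\begin{remark}
The field does not have to be constant on the left side. Write $z_j=s_j+it_j$ and replace $\lambda\alpha$ by any $C^1$ one-form $A$ such that $\sum_jdA(\partial_{s_j},\partial_{t_j})\ge2n\lambda$. Then \eqref{div} becomes $\mathrm{div}\,\xi\ge2n\lambda$ on each slice, and Lemma \ref{flux} still holds for $\psi\in C_c^\infty$. The bottom of the spectrum is thus again at least $E_0(\Omega^\sharp,V^\sharp)$.
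\end{remark}

For nonlinear problems we need the following rigidity statement.

\begin{theorem}\label{equality}
Let $W$ be a symmetric function on $\R^d$, locally bounded and bounded above, which is not almost everywhere equal to a function of $y$ alone. Let $E=E(\R^d,W)$. If $\psi\in\cH$, $v=|\psi|^\sharp$ and $\int|W|v^2<\infty$, then
\begin{equation}\label{core}
Q(\psi)-\int Wv^2\ \ge\ E\int v^2 .
\end{equation}
Assume that equality holds, and that $\psi$ is nonzero, of class $C^1$, and tends to zero at infinity. Then $v$ is a positive $C^1$ solution of $H_0v=(W+E)v$, it satisfies $v_r<-\lambda rv$ for $r>0$, and
\[
\psi=e^{i\theta}\tau_\zeta v\qquad\text{for some }\theta\in\R,\ \zeta\in\C^n .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: a positive solution.} Let $\varphi_j$ be the Dirichlet ground state of $H_0-W$ in $\{r<j,\ |y|<j\}$, normalized by $\varphi_j(0)=1$. The eigenvalues decrease to $E_0(\R^d,W)$, which equals $E$ by Theorem \ref{comparison}. By Harnack's inequality and the $W^{2,s}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a positive solution $\varphi\in W^{2,s}_{\rm loc}$ of $H_0\varphi=(W+E)\varphi$. By Lemma \ref{yor}, the function $h=\varphi/G$ is symmetric. It satisfies
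\begin{equation}\label{eqh}
h_{rr}+b\,h_r+\Delta_yh+(W+E-2n\lambda)h=0,\qquad b=\frac{2n-1}r-2\lambda r .
\end{equation}

We differentiate \eqref{eqh} with respect to $r$. On $(0,\infty)\times\R^k$, the function $f=-h_r$ is continuous, nonnegative and locally in $H^1$. In the sense of distributions,
\[
-f_{rr}-bf_r-\Delta_yf-(b_r+W+E-2n\lambda)f=-h\,W_r\ \ge0 .
\]
By the weak Harnack inequality \cite[Theorem 8.18]{GT}, either $f>0$ everywhere or $f\equiv0$. In the second case \eqref{eqh} would make $W$ a function of $y$. Therefore $\sigma=f/h>0$ for $r>0$.

\emph{Step 2: the inequality.} We apply Lemma \ref{picone} to $\chi(x/j)v(x)$, where $\chi$ is a radial nonincreasing cutoff equal to $1$ near the origin. As $j\to\infty$, dominated convergence on the left and Fatou's lemma on the right give, together with Theorem \ref{PS},
\[
Q(\psi)-\int(W+E)v^2\ \ge\ \cR(v)-\int(W+E)v^2\ \ge\ \int\Pi(v)\ \ge0 .
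\]
This proves \eqref{core}. From now on we assume equality, so that $Q(\psi)=\cR(v)$ and $\Pi(v)=0$ almost everywhere.

\emph{Step 3: the symmetrized function.} Since $\ell\le\lambda rv$, at a point where $\ell>0$ we have $v>0$, and then $\Pi(v)\ge\sigma^2v^2>0$. Thus $\ell\le0$ almost everywhere, and $\Pi(v)=\varphi^2|\nabla(v/\varphi)|^2$. It follows that $v$ is a positive multiple of $\varphi$. In particular $v_r=-(\lambda r+\sigma)v<-\lambda rv$ for $r>0$.

\emph{Step 4: the modulus.} Let $u=|\psi|$, and fix $y$ such that the slice satisfies $\cD_{1-c_v^2}(u)=0$. By Step 3, $c_v<1$ on $(0,v(0,y))$. For small $\varepsilon>0$, put
\[
\Lambda(t)=\int_0^t\sqrt{1-c_v(s)^2}\;\mathbf 1_{s>\varepsilon}\,ds .
\]
Since $\cD_q(u)$ is linear and nonnegative in $q$, the compactly supported function $\Lambda(u(\cdot,y))$ gives equality in the P\'olya--Szeg\H{o} inequality. Its rearrangement $\Lambda(v(\cdot,y))$ has nonzero gradient where $r>0$ and $v>\varepsilon$. By the theorem of Brothers and Ziemer, the two functions are translates of each other. The center is the point where $u(\cdot,y)$ is maximal, so it does not depend on $\varepsilon$. Hence, for almost every $y$,
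\begin{equation}\label{center}
u(z,y)=v(z-\zeta(y),y).
\end{equation}

Suppose that $k\ge1$. Locally in $y$ and for $\varepsilon$ small, $\zeta(y)$ is the barycenter of $(u(\cdot,y)-\varepsilon)_+^2$, and $(u-\varepsilon)_+^2$ belongs to $C_c^1(\R^d)$. So $\zeta$ can be taken of class $C^1$, and then \eqref{center} holds everywhere. We differentiate it in $y$. The cross term is odd in $z-\zeta(y)$, so
\[
\int|\nabla_yu|^2=\int|\nabla_yv|^2+\frac1{2n}\int|\nabla\zeta(y)|^2\,v_r^2 .
\]
By the equality statement in Theorem \ref{PS}, the last integral vanishes. Hence $\zeta$ is constant.

\emph{Step 5: the phase.} After a magnetic translation we have $|\psi|=v>0$, so $\psi=ve^{i\theta}$ with $\theta\in C^1(\R^d)$. The function $\alpha\cdot\nabla\theta$ has mean zero on each circle $\{(e^{is}z,y):s\in\R\}$, and $v$ is constant on these circles. Integrating over increasing cylinders, we get
\[
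Q(\psi)=Q_0(v)+\int v^2|\nabla\theta|^2 .
\]
In particular $Q_0(v)<\infty$, so \eqref{Q0R} applies to $v$. As $\ell\le0$, it gives $Q_0(v)=\cR(v)=Q(\psi)$. Therefore $\theta$ is constant.
\end{proof}

\section{Ground states of nonlinear equations}

In this section $2<p<\infty$ if $d=2$, and $2<p<\frac{2d}{d-2}$ if $d\ge3$. The minimizers considered below are of class $C^1$ and tend to zero at infinity. Indeed, by the Euler--Lagrange equation and Kato's inequality, their modulus $u\in H^1$ satisfies $-\Delta u\le C(u+u^{p-1})$. Since $p$ is subcritical, Moser iteration and the local bound for subsolutions show that $u$ is bounded and tends to zero. Local elliptic regularity then applies to the equation itself.

\subsection{The magnetic Schr\"odinger equation}

For $m>-2n\lambda$, let
\begin{equation}\label{defS}
\mathcal S=\inf_{\psi\in\cH\setminus\{0\}}\frac{Q(\psi)+m\|\psi\|_2^2}{\|\psi\|_p^2}.
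\end{equation}
This number is positive, by the bound $Q(\psi)\ge2n\lambda\|\psi\|_2^2$ and the diamagnetic and Sobolev inequalities. Suitable multiples of the minimizers are the ground states of \eqref{NLS}. For their existence we refer to \cite{EL}.

\begin{theorem}\label{ground}
Let $\lambda>0$ and $m>-2n\lambda$. Every ground state of \eqref{NLS} is of the form $e^{i\theta}\tau_\zeta v$, where $v=v(r,y)$ is positive, strictly decreasing in $r$, and solves
\begin{equation}\label{real}
-\Delta v+\lambda^2r^2v+mv=v^{p-1}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\psi$ be a minimizer of \eqref{defS} with $\|\psi\|_p=1$. Put $v=|\psi|^\sharp$ and $W=\mathcal Sv^{p-2}$. The function $W$ is bounded and symmetric. It is not a function of $y$ alone, because $v$ is a nonzero element of $L^2$. By H\"older's inequality, for every $\chi\in\cH$,
\[
\int W|\chi|^2\le\mathcal S\|\chi\|_p^2\le Q(\chi)+m\|\chi\|_2^2 .
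\]
So $E(\R^d,W)\ge-m$. On the other hand $\int Wv^2=\mathcal S$, and therefore
\[
Q(\psi)-\int Wv^2=-m\int v^2 .
\]
Comparing with \eqref{core}, we see that $E(\R^d,W)=-m$ and that equality holds in \eqref{core}. Theorem \ref{equality} gives the result, after multiplication of $\psi$ by $\mathcal S^{1/(p-2)}$.
\end{proof}

In particular, the sharp constant \eqref{defS} is attained by real functions of $(r,y)$, for which the magnetic field acts as a harmonic trap. When $k=0$ one can say more.

\begin{corollary}
If $k=0$, and in particular in the plane, the ground state of \eqref{NLS} is unique up to a constant phase and a magnetic translation.
\end{corollary}

\begin{proof}
In $\R^N$, $N\ge2$, the equation $-\Delta v+(|x|^2+\mu)v=v^{p-1}$, with $\mu>-N$ and $p>2$ subcritical, has exactly one positive radial solution of finite energy \cite{HO,SW}. Equation \eqref{real} reduces to it by scaling.
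\end{proof}

\subsection{Rotating condensates and the polaron}

Let $U\ge0$ be a locally bounded function of $(r,y)$ which is nondecreasing in $r$. Let $g,g'\ge0$ be not both zero, with $g'=0$ unless $d=3$. We consider
\begin{gather*}
\mathcal E(\psi)=Q(\psi)+\int U|\psi|^2-\cN(|\psi|^2),\\
\cN(\rho)=g\int\rho^{p/2}+g'\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,dx\,dx' .
\end{gather*}

\begin{theorem}\label{mass}
Every minimizer of $\mathcal E$ on $\{\psi\in\cH:\|\psi\|_2=1\}$ is of the form $e^{i\theta}\tau_\zeta v$, where $v=v(r,y)$ is positive and strictly decreasing in $r$. If $U$ is strictly increasing in $r$, then $\zeta=0$.
\end{theorem}

\begin{proof}
Let $\psi$ be a minimizer and $v=|\psi|^\sharp$. Put
\[
F=\frac{gp}2v^{p-2}+2g'\,|x|^{-1}*v^2,\qquad W=F-U,\qquad\kappa=\int Fv^2-\cN(v^2).
\]
The function $F$ is bounded, nonnegative and symmetric. It is not zero, and it tends to zero as $r\to\infty$ for almost every $y$. Since $-U$ is also symmetric, $W$ satisfies the assumptions of Theorem \ref{equality}. Let $E=E(\R^d,W)$.

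The functional $\cN$ is convex, because the Coulomb kernel is positive definite, and $F$ is its derivative at $v^2$. So $\cN(|\chi|^2)\ge\int F|\chi|^2-\kappa$ for every $\chi\in C_c^\infty$. Taking the infimum over normalized $\chi$, we obtain $\mathcal E(\psi)\le E+\kappa$.

In the other direction, the Hardy--Littlewood and Riesz inequalities on the slices give $\int U|\psi|^2\ge\int Uv^2$ and $\cN(|\psi|^2)\le\cN(v^2)$. Hence, by \eqref{core},
\[
\mathcal E(\psi)\ \ge\ Q(\psi)-\int Wv^2+\kappa\ \ge\ E+\kappa .
\]
Thus equality holds in \eqref{core}, and Theorem \ref{equality} applies. We also get $\int U|\psi|^2=\int Uv^2$. If $U$ is strictly increasing in $r$, this forces $\zeta=0$, because a centered ball then has a strictly smaller $U$-integral than any of its other translates.
\end{proof}

\begin{remark}
Take $d=2$, $p=4$, $g'=0$ and $U=(1-\lambda^2)r^2$ with $0<\lambda\le1$. Then $\mathcal E$ is the Gross--Pitaevskii energy of an attractive condensate in the trap $r^2$, in a frame rotating at $\lambda$ times the critical speed. Whenever a minimizer exists, it has no vortex. Up to the symmetries above, it is a minimizer for the trap at rest, since $\mathcal E$ does not depend on $\lambda$ on real radial functions.

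For $d=3$, $U=0$ and $g=0$, $\mathcal E$ is the magnetic Pekar functional, whose minimizers were constructed in \cite{GHW}. They are therefore cylindrically symmetric for every field strength.
\end{remark}

\section{Faber--Krahn inequalities}

In this section $k=0$, and we write $E(\Omega)=E(\Omega,0)$.

\subsection{Sharp stability in $\C^n$}

The Fraenkel asymmetry $\mathcal A(\Omega)$ is the infimum of $|\Omega\triangle B'|/|\Omega|$ over the balls $B'$ of volume $|\Omega|$.

\begin{theorem}\label{stability}
Let $B\subset\C^n$ be the centered ball of radius $R$. There is $\gamma=\gamma(n,\lambda,R)>0$ such that every open set $\Omega\subset\C^n$ with $|\Omega|=|B|$ satisfies
\[
E(\Omega)-E(B)\ \ge\ \gamma\,\mathcal A(\Omega)^2 .
\]
The exponent $2$ cannot be lowered.
\end{theorem}

\begin{proof}
The constants $C$ below depend only on $n,\lambda,R$. Let $E=E(B)=E_0(B,0)$, and note that $E>2n\lambda$. Let $\varphi$ be the normalized ground state of $H_0$ in $B$, and put $h=\varphi/G$ and $\sigma=-h_r/h$. Both $h$ and $G$ are nonincreasing, so the equation for $h$ gives
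\[
-r^{2n-1}G^2h_r=(E-2n\lambda)\int_0^rs^{2n-1}G^2h\,ds\ \ge\ \frac{E-2n\lambda}{2n}\,r^{2n}G^2h .
\]
Thus
\begin{equation}\label{sigma}
\sigma\ge\vartheta\lambda r,\qquad\vartheta=\frac{E-2n\lambda}{2n\lambda}>0 .
\end{equation}
Let $\psi\in C_c^\infty(\Omega)$ with $\|\psi\|_2=1$. Put $u=|\psi|$, $v=u^\sharp$ and $\delta=Q(\psi)-E\ge0$. It is enough to prove that $\mathcal A(\Omega)^2\le C\delta$.

\emph{Step 1: $v$ is close to $\varphi$.} By Theorem \ref{PS} and Lemma \ref{picone}, $\int\Pi(v)\le\delta$. From $\ell\le\lambda rv$ and \eqref{sigma} we get $\ell_+\le|\ell+\sigma v|/(1+\vartheta)$. Therefore, using \eqref{GSR},
\begin{equation}\label{close}
Q_0(v)-E=\int(\ell+\sigma v)^2\le C\int\Pi(v)\le C\delta .
\end{equation}
The operator $H_0$ has a spectral gap in $B$, and $v$ is nonnegative and normalized. Hence $\|v-\varphi\|_{H^1}^2\le C\delta$.

\emph{Step 2: the P\'olya--Szeg\H{o} deficit is small.} Let $c_0=(1+\vartheta/2)^{-1}$ and $c=\min(c_v,c_0)$. The functions $I(c(v))$ and $I(c_v(v))$ can differ only where $|v_r|<(1+\vartheta/2)\lambda rv$. There \eqref{sigma} gives $\ell+\sigma v\ge\frac\vartheta2\lambda rv$, so that
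\[
I(c_v(v))-I(c(v))\le v_r^2+\lambda^2r^2v^2\le C(\ell+\sigma v)^2 .
\]
By \eqref{close}, we obtain $\int I(c(v))\ge\cR(v)-C\delta\ge E-C\delta$. Then \eqref{withc} yields $\cD_{1-c^2}(u)\le C\delta$. Now $1-c^2\ge1-c_0^2>0$, and $\cD_q(u)$ is linear and nonnegative in $q$. So for every bounded Borel $q\ge0$,
\begin{equation}\label{deficit}
\cD_q(u)\le C\|q\|_\infty\,\delta .
\end{equation}

\emph{Step 3: comparison with the torsion problem.} We have $\varphi=f(r^2)$, with $f$ smooth on $[0,R^2]$. Moreover $f'<0$ on this closed interval, by \eqref{sigma} and Hopf's lemma. Hence there is an increasing function $\Lambda$ on $[0,\infty)$, with $\Lambda(0)=0$ and $\Lambda'$ bounded and Lipschitz, such that
\[
\Lambda(\varphi)=\frac{R^2-r^2}{4n}.
\]
This is the torsion function of $B$. We write
\[
\nabla\Lambda(v)-\nabla\Lambda(\varphi)=\Lambda'(v)(\nabla v-\nabla\varphi)+(\Lambda'(v)-\Lambda'(\varphi))\nabla\varphi .
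\]
By Step 1, the square of the $L^2$ norm of this vector field is at most $C\delta$. We now use $\Lambda(u)$ as a test function for the torsional rigidity $\mathcal T(\Omega)$, which is defined in the Appendix. By \eqref{deficit},
\begin{align*}
\mathcal T(\Omega)&\ge2\int\Lambda(v)-\int|\nabla\Lambda(v)|^2-\cD_{(\Lambda')^2}(u)\\
&=\mathcal T(B)-\int|\nabla\Lambda(v)-\nabla\Lambda(\varphi)|^2-\cD_{(\Lambda')^2}(u)\ \ge\ \mathcal T(B)-C\delta .
\end{align*}
The quantitative Saint-Venant inequality \eqref{SV} gives $\mathcal A(\Omega)^2\le C\delta$.

\emph{Optimality.} Let $L_\varepsilon=\mathrm{diag}(e^\varepsilon,e^{-\varepsilon},1,\dots,1)$. The magnetic Rayleigh quotient of $\varphi\circ L_\varepsilon^{-1}$ is a smooth function of $\varepsilon$. By Theorem \ref{comparison}, it is minimal at $\varepsilon=0$, where it equals $E$. Thus $E(L_\varepsilon B)-E=O(\varepsilon^2)$, while $\mathcal A(L_\varepsilon B)$ is of order $|\varepsilon|$.
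\end{proof}

\subsection{The spaces $\mathbb{CH}^n$ and $\mathbb{CP}^1$}

Let $\mathbb M$ be either $\mathbb{CH}^n$ or the inhomogeneous chart of $\mathbb{CP}^1$, with the metric and the stochastic area form of \cite{BW}. If $r$ is the distance from the origin, this form is dual to $a(r)J\nabla r$, where
\[
a=\tanh r\ \text{ on }\mathbb{CH}^n,\qquad a=\tan r\ \text{ on }\mathbb{CP}^1 .
\]
We define $Q$ and $E(\Omega,V)$ as before, and $\sharp$ now denotes rearrangement on geodesic balls centered at the origin.

\begin{theorem}\label{curved}
Let $\Omega\Subset\mathbb M$ be open and let $V$ be a bounded Borel function on $\Omega$. If $\mathbb M$ is $\mathbb{CH}^1$ or the chart of $\mathbb{CP}^1$, then $E(\Omega,V)\ge E(\Omega^\sharp,V^\sharp)$ for every $\lambda>0$. The same holds on $\mathbb{CH}^n$, $n\ge2$, provided that geodesic balls minimize the perimeter at fixed volume.
\end{theorem}

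\begin{proof}
We follow Section 2, with $\lambda r$ replaced by $\lambda a(r)$ in $Q_0$, $H_0$, $\ell$ and $I$. The radial Laplacian is $\partial_r^2+((2n-1)\coth r+\tanh r)\partial_r$ on $\mathbb{CH}^n$, and $\partial_r^2+(\cot r-\tan r)\partial_r$ on $\mathbb{CP}^1$. In both cases we find $\mathrm{div}(a\nabla r)=2n$, and hence $|B_r|=a(r)|\partial B_r|/2n$. On a K\"ahler manifold $\mathrm{div}(J\nabla\theta)=0$. These identities give \eqref{div}, \eqref{tonelli} and \eqref{Q0R}. The P\'olya--Szeg\H{o} inequality follows from the isoperimetric property of balls, which is classical on the hyperbolic plane and on the sphere. So Theorem \ref{PS} holds for $\psi\in C_c^\infty(\mathbb M)$.

We take $G=(\cosh r)^{-\lambda}$ on $\mathbb{CH}^n$ and $G=(\cos r)^\lambda$ on $\mathbb{CP}^1$. Then $G_r=-\lambda aG$ and $H_0G=2n\lambda G$. If $r_t$ is the radial part of the Brownian motion, the process
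\[
M_t=e^{n\lambda t}\,\frac{G(r_t)}{G(r_0)}\exp\Big(-\frac{\lambda^2}2\int_0^ta(r_s)^2ds\Big)
\]
is a martingale, bounded on bounded time intervals. It is the density used in \cite{BW}, with $\lambda$ changed into $-\lambda$ in the hyperbolic case. Under the new probability, $r_t$ is a one-dimensional diffusion, with the additional drift $-\lambda a(r)$. The coupling in Lemma \ref{yor} therefore applies. Lemma \ref{picone} and the proof of Theorem \ref{comparison} are unchanged.
\end{proof}

\begin{remark}
For $n\ge2$, the isoperimetric assumption is the Gromov--Ros conjecture. A proof is given in the recent preprint of Kalaj \cite{Ka}. Nothing else in this paper depends on it.
\end{remark}

\section{Appendix: Rearrangements}

The facts used above are gathered here. Unless another source is given, see \cite[Chapters 3 and 7]{LL} and \cite{BZ}.

Let $B_r$ be the centered ball of radius $r$ in $\C^n$, and let $\Omega_y=\{z:(z,y)\in\Omega\}$. We define
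\begin{gather*}
\Omega^\sharp=\{(z,y):|B_{|z|}|<|\Omega_y|\},\\
V^\sharp(z,y)=\sup\big\{t:\ |\{z'\in\Omega_y:V(z',y)>t\}|>|B_{|z|}|\big\},\qquad(z,y)\in\Omega^\sharp .
\end{gather*}
For a function $u\ge0$ on $\R^d$, we take $\Omega=\R^d$. If $\Omega$ is open, then $y\mapsto|\Omega_y|$ is lower semicontinuous, so $\Omega^\sharp$ is open. The slice volumes of a compact set are upper semicontinuous. Consequently, if $u$ has compact support in $\Omega$, then $u^\sharp$ has compact support in $\Omega^\sharp$.

\begin{itemize}
\item On each slice, rearrangement preserves the distribution of $u$, commutes with continuous nondecreasing functions, and is a contraction of $L^2$.

\item \emph{Hardy--Littlewood.} We have $\int Vu^2\le\int V^\sharp(u^\sharp)^2$. In particular, $\int Uu^2\ge\int U(u^\sharp)^2$ when $U(r,y)\ge0$ is nondecreasing in $r$.

\item \emph{Riesz.} If $\Gamma\ge0$ is radial and nonincreasing on $\C^n$ and $f_1,f_2\ge0$, then $\int f_1(\Gamma*f_2)\le\int f_1^\sharp(\Gamma*f_2^\sharp)$. The convolution of two nonnegative radial nonincreasing functions is again radial and nonincreasing.

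\item \emph{P\'olya--Szeg\H{o}.} If $0\le u\in H^1(\R^d)$, then $u^\sharp\in H^1(\R^d)$ and $\|\nabla_zu^\sharp\|_2\le\|\nabla_zu\|_2$. Moreover $\|\nabla_yu^\sharp\|_2\le\|\nabla_yu\|_2$, as one sees by applying the contraction property to difference quotients.

\item \emph{Brothers--Ziemer} \cite{BZ}. Let $0\le u\in H^1(\C^n)$ have compact support. Assume that $\|\nabla u^\sharp\|_2=\|\nabla u\|_2$, and that the set $\{\nabla u^\sharp=0,\ 0<u^\sharp<\operatorname{ess\,sup}u\}$ has measure zero. Then $u$ is almost everywhere a translate of $u^\sharp$.

\item \emph{Brasco--De Philippis--Velichkov} \cite{BDV}. Let
\[
\mathcal T(\Omega)=\sup_{f\in H_0^1(\Omega)}\Big(2\int f-\int|\nabla f|^2\Big).
\]
For every ball $B\subset\C^n$ there is $\gamma_0>0$ such that all open sets with $|\Omega|=|B|$ satisfy
\begin{equation}\label{SV}
\mathcal T(B)-\mathcal T(\Omega)\ge\gamma_0\,\mathcal A(\Omega)^2 .
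\end{equation}
\end{itemize}

\end{document}
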